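\documentclass[11pt]{article}

\usepackage{latexsym,amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{On the number of distinct angles spanned by points in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Corr\'adi, Erd\H{o}s and Hajnal conjectured that $n$ points in the plane, not all on a line,
span at least $n-2$ distinct angles in $[0,\pi)$. We prove this conjecture for all sufficiently
large $n$, and determine the sets that attain the minimum. Both results follow from a stability
theorem: a set of $n$ points spans $\Omega(n^{41/36}/\log^{1/9}n)$ distinct angles, unless it is
contained in a circle together with its center, or in a line together with two points that are
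symmetric about it.
\end{abstract}

\section{Introduction}

For a finite set $P$ in the plane, let $a(P)$ denote the number of distinct values in $[0,\pi)$
taken by the angles $\angle qpr$, where $p,q,r$ are distinct points of $P$. How small can $a(P)$
be, if $P$ consists of $n$ points and is not contained in a line? The regular $n$-gon has
$a(P)=n-2$, and Corr\'adi, Erd\H{o}s and Hajnal conjectured that no such set spans fewer angles
(see \cite{EP95} and \cite[Section 6.2]{BMP}).

A linear lower bound follows from the weak Dirac theorem of Beck \cite{Beck} and of Szemer\'edi
and Trotter \cite{ST83}, which provides a point incident to $\Omega(n)$ spanned lines. From Han's
version of that theorem \cite{Han}, Fleischmann et al.~\cite{F1} deduced that $a(P)\ge n/6$.
Even for sets with no three points collinear and no four cocircular we are not aware of an earlier
superlinear bound; the best known constructions of such sets span $O(n^2)$ angles \cite{F2}.
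The work closest to ours concerns sets in convex position, that is, vertex sets of strictly convex
polygons.

\begin{theorem}[{\bf Konyagin, Passant and Rudnev \cite{KPR}}]\label{kpr}
If $n$ points in convex position span $Kn$ distinct angles, then either $K=\Omega(n^{1/4})$, or
$\Omega(n/K)$ of the points are cocircular.
\end{theorem}

Our main result confirms the conjecture for all large $n$.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ such that every set $P$ of $n\ge n_0$ points in the plane, not
all on a line, satisfies $a(P)\ge n-2$. Equality holds if and only if $P$ is similar to one of the
three examples below.
\end{theorem}

\noindent{\bf Examples.}

\noindent (i) The vertices of a regular $n$-gon.

\noindent (ii) For $n$ odd, the vertices and the center of a regular $(n-1)$-gon.

\noindent (iii) For $n$ odd, the points $(0,1)$, $(0,-1)$, and
$\bigl(\cot\frac{j\pi}{n-1},0\bigr)$, for $j=1,\ldots,n-2$.

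\medskip
In each example all angles are multiples of $\pi/h$, where $h=n$ in (i) and $h=n-1$ in (ii) and
(iii). An angle in $(0,\pi)$ belongs to a triangle whose other two angles are at least $\pi/h$, so
there are at most $h-2$ such angles. The angle $0$ occurs in (ii) and (iii) only. Hence
$a(P)\le n-2$ in all three cases. Some authors count only the angles in $(0,\pi)$; with that
convention, Theorem~\ref{main} shows that, for large $n$, the minimum is $n-2$ when $n$ is even and
$n-3$ when $n$ is odd. The constant $n_0$ is effective, but we have not computed it, and our
argument leaves the conjecture open for $n<n_0$.

Call a set \emph{degenerate} if it is contained in the union of a circle and its center, or in the
union of a line and two points that are mirror images of each other in that line.
Theorem~\ref{main} is derived from the fact that all other sets span far more than $n$ angles.

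\begin{theorem}\label{stab}
Every non-degenerate set $P$ of $n$ points in the plane satisfies
$a(P)=\Omega\bigl(n^{41/36}/\log^{1/9}n\bigr)$.
\end{theorem}

In particular, this bound holds for large sets with no three points collinear and no four
cocircular. Most of the work goes into the following case of Theorem~\ref{stab}. Its second part
also strengthens both alternatives of Theorem~\ref{kpr}.

\begin{theorem}\label{spread}
There is an absolute constant $\eps>0$ with the following property. If $P$ is a set of $n$ points in
the plane, and no line or circle contains more than $\eps n$ of them, then
$$
a(P)=\Omega\bigl(n^{41/36}/\log^{1/9}n\bigr).
$$
If, in addition, $P$ is in convex position, then $a(P)=\Omega\bigl(n^{25/18}/\log^{1/9}n\bigr)$.
\end{theorem}

The plan of the proof resembles the one in the work of Raz, Sharir and Shkredov \cite{RSS} on unit-area
triangles in convex grids. They bring information on popular differences into a planar problem,
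express the problem as an incidence count in which objects occur with multiplicity, bound the number
of objects of each multiplicity, and treat the rich and the poor objects separately. Here the popular
differences are those of the set of angles, and the objects with multiplicity are circles. The sets of
Szemer\'edi--Trotter type that drive \cite{RSS} also handle the case where many points are collinear
or cocircular.

A second idea, that neighboring points are seen under few distinct angles, is close to the use of the
convex order in \cite{KPR}, and goes back to the consecutive-differences arguments of
\cite{Sol05,RSSS}. A general point set has no suitable order. We replace it by a matching with few
crossings, and show that the same matching also keeps the multiplicities of the circles small
(Lemma~\ref{match}).

We rely on the following known results. A line or a circle \emph{separates} two points if they lie
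strictly on different sides of it.

\begin{theorem}[{\bf Szemer\'edi and Trotter \cite{ST83}, Sz\'ekely \cite{Sz}}]\label{ST}
There are $O(n^{2/3}L^{2/3}+n+L)$ incidences between $n$ points and $L$ simple curves in the plane,
if any two of the curves have at most one common point. In particular, for $k\ge2$, only
$O(n^2/k^3+n/k)$ lines contain $k$ or more of the points.
\end{theorem}

\begin{theorem}[{\bf Aronov and Sharir \cite{AS}, Agarwal et al.~\cite{ANPPSS}, Marcus and Tardos
\cite{MT}}]\label{circ}
There are
$$
O\bigl(n^{2/3}L^{2/3}+n^{6/11}L^{9/11}\log^{2/11}n+n+L\bigr)
$$
incidences between $n\ge2$ points and $L$ distinct circles in the plane. In particular, if $k$ exceeds
a suitable absolute constant, only $O(n^2/k^3+n^3\log n/k^{11/2}+n/k)$ circles contain $k$ or more of
the points.
\end{theorem}

\begin{theorem}[{\bf Guth and Katz \cite[Theorem 4.5]{GK}}]\label{GK}
Given $L$ lines in $\R^3$, at most $B$ of which lie in any plane, and given $\mu\ge3$, the number of
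points that lie on at least $\mu$ of the lines is $O(L^{3/2}/\mu^2+LB/\mu^3+L/\mu)$.
\end{theorem}

\begin{theorem}[{\bf Chazelle and Welzl \cite{CW}}]\label{CW}
Every set of $n$ points in the plane contains $\lfloor n/2\rfloor$ disjoint pairs such that each line
and each circle separates $O(n^{1/2})$ of the pairs.
\end{theorem}

Theorem~\ref{CW} is the theorem on matchings with low crossing number, applied to open discs and
halfplanes, whose dual shatter function is quadratic. For the form without logarithmic factors see
\cite[Section 5.4]{Mat}.

Section~\ref{sec:prop} develops the lemmas on convex images and on matchings.
Theorem~\ref{spread} is proved in Section~\ref{sec:spread}, and Theorems~\ref{stab} and~\ref{main} are
deduced in Section~\ref{sec:main}.

\section{Properties of convex images and of matchings}\label{sec:prop}

Put $\T:=\R/\pi\Z$. For distinct points $p,q$, let $\theta_p(q)\in\T$ be the direction of the line
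$pq$. It is convenient to work with the set of directed angles
$$
D:=\bigl\{\theta_p(q)-\theta_p(r)~\mid~p\in P,\ q,r\in P\setminus\{p\}\bigr\}\subset\T .
$$
We have $D=-D$. Each nonzero element of $D$ is, up to sign, an angle counted by $a(P)$, so
\begin{equation}\label{Dsize}
|D|\le 2a(P)+1 .
\end{equation}

For a finite set $Y\subset\R$, let $\delta_Y(s)$ be the number of pairs $(y,y')\in Y^2$ with $y'-y=s$.
The next lemma is known. Its first part is a case of the fact that convex images are sets of
Szemer\'edi--Trotter type (see \cite{LR} and \cite[Example (i)]{RSS}), and its second part is due to
Elekes, Nathanson and Ruzsa \cite{ENR}. We include the short proof.

\begin{lemma}\label{convex}
Let $f$ be strictly monotone, and strictly convex or strictly concave, on an interval $I$. Let
$X\subset I$ have $m\ge1$ elements, and put $Y:=f(X)$. Then, for every $\tau>0$,
\begin{equation}\label{tail}
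\bigl|\{s\mid\delta_Y(s)\ge\tau\}\bigr|=O\left(\frac{m|X-X|^2}{\tau^3}\right).
\end{equation}
Consequently, $|X-X|\cdot|Y-Y|=\Omega(m^{5/2})$.
\end{lemma}

\noindent{\bf Proof.}
Denote the set in \eqref{tail} by $S_\tau$, and put $U:=|X-X|\ge m$. We may assume that $\tau\le m$,
since otherwise $S_\tau$ is empty. Translate the graph of $f$ by each of the $m^2$ vectors $-(c,y)$,
for $(c,y)\in X\times Y$. Any two of these curves meet at most once. For each representation
$s=f(x)-y$ of an element $s\in S_\tau$, and each $c\in X$, the point $(x-c,s)\in(X-X)\times S_\tau$
lies on the curve indexed by $(c,y)$. Theorem~\ref{ST} gives
$$
m\tau|S_\tau|=O\bigl((m^2U|S_\tau|)^{2/3}+U|S_\tau|+m^2\bigr).
$$
If the first term dominates, we get \eqref{tail}. If the second one does, then $\tau=O(U/m)$, and
$|S_\tau|\le m^2/\tau=O(U^2/\tau^3)$. If the third one does, then
$|S_\tau|=O(m/\tau)=O(m^3/\tau^3)$. So \eqref{tail} holds in all cases.

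Now take $\tau:=m^2/(2|Y-Y|)$. The differences outside $S_\tau$ account for at most half of the pairs
in $Y^2$. Hence
$$
\frac{m^2}{2}\le\sum_{i\ge0}2^{i+1}\tau\,|S_{2^i\tau}|=O\left(\frac{mU^2}{\tau^2}\right)
=O\left(\frac{U^2|Y-Y|^2}{m^3}\right),
$$
which is the second assertion. $\hfill\Box$

\medskip
This is enough to deal with sets that have many points on one line or circle.

\begin{lemma}\label{many}
If $P$ is non-degenerate, and a line or a circle $\gamma$ contains $m\ge3$ of its points, then
$a(P)=\Omega(m^{5/4})$.
\end{lemma}

\noindent{\bf Proof.}
We find $X$ and $f$ as in Lemma~\ref{convex}, with $|X|\ge m/4$, such that both $X-X$ and $f(X)-f(X)$
are contained in $[-\pi,\pi]$ and reduce modulo $\pi$ to subsets of $D$. Both difference sets then have
at most $3|D|$ elements, and the claim follows from Lemma~\ref{convex} and \eqref{Dsize}.

Suppose first that $\gamma$ is a line, say the $x$-axis. Since $P$ is non-degenerate, it contains points
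$p_1=(u_1,v_1)$ and $p_2=(u_2,v_2)$, both off $\gamma$, with $(u_1,|v_1|)\ne(u_2,|v_2|)$. Put
$\varphi_j(t):=\arctan\bigl((t-u_j)/|v_j|\bigr)$. The line through $p_j$ and $(t,0)$ has direction
$\pi/2\pm\varphi_j(t)$, where the sign depends only on $j$. Both functions are strictly increasing, and
$$
\frac{\varphi_2'(t)}{\varphi_1'(t)}=\frac{|v_2|}{|v_1|}\cdot\frac{(t-u_1)^2+v_1^2}{(t-u_2)^2+v_2^2}.
$$
This ratio is not constant, and the numerator of its derivative has degree at most two. So $\R$ splits
into at most three intervals on which the ratio is strictly monotone. One of them, $J$, contains at
least $m/3$ values $t$ with $(t,0)\in P$. Take $X$ to be the image of these values under $\varphi_1$,
and $f:=\varphi_2\circ\varphi_1^{-1}$ on $\varphi_1(J)$.

Suppose next that $\gamma$ is a circle. Some point of $P$ is neither on $\gamma$ nor its center. Using
complex coordinates and a similarity, we may assume that $\gamma=\{e^{2ix}\mid 0\le x<\pi\}$, and that
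this point is a real number $\rho>0$, with $\rho\ne1$. Let $f(x)$ be a continuous branch of
$\arg(e^{2ix}-\rho)$. Then
$$
f'(x)=1+\frac{1-\rho^2}{1-2\rho\cos2x+\rho^2}.
$$
This is strictly monotone on $[0,\pi/2]$ and on $[\pi/2,\pi]$, and so it vanishes at most once on each.
Cutting at these zeros, we get at most four intervals on which $f$ is as in Lemma~\ref{convex}. Take $X$
to be the set of $x$ with $e^{2ix}\in P$ in the most populated one. The corresponding arc lies in a
closed halfplane whose boundary passes through $\rho$, so $f(X)-f(X)\subset[-\pi,\pi]$, and these
differences are directed angles at $\rho$. Finally, the chord joining $e^{2ix}$ to $e^{2iy}$ has
direction $x+y+\pi/2$. Hence each element of $X-X$ is a directed angle at a third point of
$P\cap\gamma$. $\hfill\Box$

\medskip
We turn to matchings. Given a set $M$ of disjoint pairs of points, define the \emph{multiplicity}
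$w(C)$ of a circle $C$ to be the number of pairs in $M$ with both points on $C$.

\begin{lemma}\label{match}
Every set $P$ of $n$ points in the plane contains a set $M$ of $\lfloor n/2\rfloor$ disjoint pairs with
the following properties.

\noindent{\rm(a)} Each line separates at most $\kappa$ pairs of $M$, where $\kappa=O(n^{1/2})$, and
$\kappa=2$ if $P$ is in convex position.

\noindent{\rm(b)} For each $\mu\ge3$, the number of circles of multiplicity at least $\mu$ is
$O(n^{3/2}/\mu^2+n/\mu)$.
\end{lemma}

\noindent{\bf Proof.}
If $P$ is in convex position, let $M$ consist of $\lfloor n/2\rfloor$ disjoint edges of its convex hull.
Otherwise take $M$ from Theorem~\ref{CW}. Property (a) holds in both cases.

Represent the circle $x^2+y^2=\xi_1x+\xi_2y+\xi_3$ by the point $\xi\in\R^3$. For a nonzero vector
$u\in\R^4$, let $h_u$ be the set $\{\xi\mid u_1\xi_1+u_2\xi_2+u_3\xi_3=u_4\}$, and for a point $q=(x,y)$
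put $\hat q:=(x,y,1,x^2+y^2)$. A circle passes through $q$ exactly when its representative lies on the
plane $h_{\hat q}$. For $q\ne q'$ the planes $h_{\hat q}$ and $h_{\hat q'}$ are not parallel. So the
circles through a pair $e=\{q,q'\}$ correspond to the points of the line
$e^*:=h_{\hat q}\cap h_{\hat q'}$. Different pairs give different lines, because two circles share at
most two points. The multiplicity of a circle is the number of lines $e^*$, for $e\in M$, through its
representative. By Theorem~\ref{GK}, it suffices to show that any plane $h_u$ contains $O(n^{1/2})$ of
these lines.

If $e=\{q,q'\}$ and $e^*\subset h_u$, then
\begin{equation}\label{pencil}
u=\lambda\hat q+\lambda'\hat q'
\end{equation}
for some reals $\lambda,\lambda'$. The first three coordinates of \eqref{pencil} say that the line $qq'$
passes through the projective point $(u_1:u_2:u_3)$. At most two edge lines of a strictly convex polygon
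pass through any projective point, which settles the case of convex position.

In the general case we classify the pairs satisfying \eqref{pencil} by the sign of $\lambda\lambda'$.
Note that if $\phi$ is a linear functional on $\R^4$, and $\phi(\hat q)\phi(\hat q')<0$, then
$\{z\mid\phi(\hat z)=0\}$ is a line or a circle that separates $q$ and $q'$. So, for a fixed $\phi$, this
inequality holds for only $O(n^{1/2})$ pairs of $M$.

If $\lambda\lambda'=0$, then $e$ contains the unique point $z$ for which $\hat z$ is proportional to $u$.
There is at most one such pair in $M$.

For the pairs with $\lambda\lambda'>0$, fix a functional $\phi$ such that $\phi(u)=0$, and
$\phi(\hat z)\ne0$ for all $z\in P$ with $\hat z$ not proportional to $u$. For these pairs neither
$\hat q$ nor $\hat q'$ is proportional to $u$, and $\lambda\phi(\hat q)+\lambda'\phi(\hat q')=0$. Thus
$\phi(\hat q)\phi(\hat q')<0$.

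For the pairs with $\lambda\lambda'<0$, use the bilinear form
$$
\langle u,v\rangle:=u_3v_4+u_4v_3-2u_1v_1-2u_2v_2,
$$
which satisfies $\langle\hat z,\hat z'\rangle=|z-z'|^2$, and take $\phi:=\langle u,\cdot\rangle$. By
\eqref{pencil} we have $\phi(\hat q)=\lambda'|q-q'|^2$ and $\phi(\hat q')=\lambda|q-q'|^2$. Again
$\phi(\hat q)\phi(\hat q')<0$.

Each of the three classes therefore has $O(n^{1/2})$ pairs, and (b) follows. $\hfill\Box$

\section{Proof of Theorem~\ref{spread}}\label{sec:spread}

Let $0<\eps<1/10$ be a small absolute constant, and assume that no line or circle contains more than
$\eps n$ points of $P$. Until the last step, the constants in the $O(\cdot)$ notation do not depend on
$\eps$. We may assume that $n$ is large, as the theorem is trivial for bounded $n$.

Take $M$ and $\kappa$ from Lemma~\ref{match}, and order each pair of $M$ arbitrarily. A \emph{flag} is a
pair $(e,p)$, where $e=(q,q')\in M$ and $p\in P$ is not on the line $qq'$. Its \emph{angle} is
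$$
s(e,p):=\theta_p(q')-\theta_p(q)\in\T\setminus\{0\}.
$$
There are at least $\lfloor n/2\rfloor(1-\eps)n\ge 2n^2/5$ flags. We first show that if $D$ is small,
then most flags have their angle in a much smaller set.

\paragraph{Popular differences.}
The points of $D$ cut $\T$ into $|D|$ open arcs, which we call \emph{gaps}. For $x,x'\in D$, let
$\dist(x,x')$ be the least number of gaps traversed by a path from $x$ to $x'$. Put
$$
T:=\frac{\kappa|D|}{\eps n},
$$
and call a pair $(x,x')\in D^2$ \emph{close} if $1\le\dist(x,x')\le T$. There are at most $2|D|T$ close
pairs. Let $\Delta$ be the set of all $s\in\T$ that can be written as $x'-x$ for at least $\eps n/2$
close pairs $(x,x')$. Then $0\notin\Delta$, and
\begin{equation}\label{Delta}
|\Delta|\le\frac{2|D|T}{\eps n/2}=\frac{4\kappa|D|^2}{\eps^2n^2}.
\end{equation}

\begin{lemma}\label{flags}
If $\eps$ is sufficiently small, then $s(e,p)\in\Delta$ for at least $n^2/3$ flags $(e,p)$.
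\end{lemma}

\noindent{\bf Proof.}
Consider the triples $(e,p,r)$, where $(e,p)$ is a flag, $e=(q,q')$, and $r\in P\setminus\{p\}$. Each
triple defines two elements of $D$,
$$
x:=\theta_p(q)-\theta_p(r),\qquad x':=\theta_p(q')-\theta_p(r),
$$
with $x'-x=s(e,p)\ne0$. Call the triple \emph{bad} if $\dist(x,x')>T$, or if the line $pr$ contains at
least $1/\eps$ points of $P$.

To count the bad triples of the first kind, fix $p$ and $r$. Pick one element $g$ in each gap, and draw
the line $\ell_g$ through $p$ in direction $\theta_p(r)+g$. As $g\notin D$, this line contains no point of
$P$ other than $p$. When $z$ moves along the segment from $q$ to $q'$, the value
$\theta_p(z)-\theta_p(r)$ moves continuously from $x$ to $x'$, and so passes through at least
$\dist(x,x')$ of the chosen elements $g$. For each of them, $\ell_g$ separates $q$ and $q'$. By
Lemma~\ref{match}(a), the sum of $\dist(x,x')$, over all $e$ for which $(e,p)$ is a flag, is at most
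$\kappa|D|$. Hence $\dist(x,x')>T$ for at most $\eps n$ of these pairs $e$. Summing over $p$ and $r$, we
get at most $\eps n^3$ bad triples of the first kind.

By Theorem~\ref{ST}, the number of pairs $(p,r)$ that span a line with at least $1/\eps$ points of $P$ is
$$
O\Bigl(\sum_k k^2\Bigl(\frac{n^2}{k^3}+\frac nk\Bigr)\Bigr)=O(\eps n^2),
$$
where $k$ runs over the values $2^i/\eps\le\eps n$, for $i\ge0$. So there are $O(\eps n^3)$ bad triples
of the second kind.

It follows that only $O(\eps n^2)$ flags belong to $n/3$ or more bad triples. For $\eps$ small enough, at
least $n^2/3$ flags remain. Let $(e,p)$ be one of them. There are at least $n/2$ points $r$ for which
$(e,p,r)$ is not bad, and fewer than $1/\eps$ of them lie on any one line through $p$. They therefore
give at least $\eps n/2$ different values $\theta_p(r)$, and hence that many different close pairs
$(x,x')$ with $x'-x=s(e,p)$. That is, $s(e,p)\in\Delta$. $\hfill\Box$

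\medskip
By the inscribed angle theorem, for $e=(q,q')$ and $s\in\T\setminus\{0\}$, all points $z$ with
$\theta_z(q')-\theta_z(q)=s$ lie on one circle $C(e,s)$, which passes through $q$ and $q'$. Let $\CC$ be
the set of distinct circles $C(e,s)$, for $e\in M$ and $s\in\Delta$. By \eqref{Delta},
\begin{equation}\label{upper}
|\CC|\le\frac n2\,|\Delta|\le\frac{2\kappa|D|^2}{\eps^2n}.
\end{equation}
Each flag in Lemma~\ref{flags} consists of a pair of $M$ and a point of $P$ that lie on a common circle of
$\CC$. Hence
\begin{equation}\label{weighted}
\sum_{C\in\CC}w(C)\,|C\cap P|\ge\frac{n^2}{3}.
\end{equation}

Call a circle \emph{rich} if it contains at least $n^{1/3}$ points of $P$, and \emph{poor} otherwise. We
split the sum in \eqref{weighted} into three parts.

\paragraph{Rich circles.}
The pairs of $M$ are disjoint, so $w(C)\le|C\cap P|$. Group the rich circles dyadically by their number of
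points, letting $k$ run over the values $2^in^{1/3}\le\eps n$, for $i\ge0$. By Theorem~\ref{circ}, they
contribute
$$
O\Bigl(\sum_k k^2\Bigl(\frac{n^2}{k^3}+\frac{n^3\log n}{k^{11/2}}+\frac nk\Bigr)\Bigr)
=O\bigl(n^{5/3}+n^{11/6}\log n+\eps n^2\bigr).
$$

\paragraph{Poor circles of multiplicity at least three.}
Group these circles dyadically by their multiplicity, letting $\mu$ run over the values
$3\cdot2^i\le n$, for $i\ge0$. By Lemma~\ref{match}(b), they contribute
$$
O\Bigl(n^{1/3}\sum_\mu\mu\Bigl(\frac{n^{3/2}}{\mu^2}+\frac n\mu\Bigr)\Bigr)=O\bigl(n^{11/6}\bigr).
$$

\paragraph{Poor circles of multiplicity at most two.}
These contribute at most twice the number of incidences between $P$ and $\CC$. By Theorem~\ref{circ},
this is
$$
O\bigl(n^{2/3}|\CC|^{2/3}+n^{6/11}|\CC|^{9/11}\log^{2/11}n+n+|\CC|\bigr).
$$

\medskip
We now fix $\eps$ so small that Lemma~\ref{flags} applies, and that, for large $n$, the first two parts add
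up to at most $n^2/6$. By \eqref{weighted}, the third part is at least $n^2/6$, which forces
$$
|\CC|=\Omega\bigl(n^{16/9}/\log^{2/9}n\bigr).
$$
Comparing with \eqref{upper}, we get
$$
|D|=\Omega\left(\frac{n^{25/18}}{\kappa^{1/2}\log^{1/9}n}\right).
$$
In general $\kappa=O(n^{1/2})$, and $\frac{25}{18}-\frac14=\frac{41}{36}$. In convex position $\kappa=2$.
Together with \eqref{Dsize}, this proves both parts of Theorem~\ref{spread}. $\hfill\Box$

\section{Proofs of Theorems~\ref{stab} and~\ref{main}}\label{sec:main}

Let $P$ be a non-degenerate set of $n$ points, where we may again assume that $n$ is large. If some line
or circle contains more than $\eps n$ points of $P$, then $a(P)=\Omega(n^{5/4})$ by Lemma~\ref{many}.
Otherwise Theorem~\ref{spread} applies. Since $\frac54>\frac{41}{36}$, Theorem~\ref{stab} follows.

In particular, for $n\ge n_0$, every non-degenerate set spans more than $n$ angles. We have already seen
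that the three examples span at most $n-2$ angles. To prove Theorem~\ref{main}, it remains to show that a
degenerate noncollinear set spans at least $n-2$ angles, and more unless it is one of the examples.

\paragraph{Sets on a circle.}
Let $Q$ consist of $m\ge5$ points $q_j=e^{2ix_j}$ of the unit circle, in counterclockwise order, with
indices taken modulo $m$. Put $X:=\{x_1,\ldots,x_m\}\subset\T$. For $j\ne k$, let $b_{j,k}\in(0,\pi)$
represent $x_k-x_j$. This is the inscribed angle that subtends the counterclockwise arc from $q_j$ to
$q_k$, and $Q$ has a point off that arc exactly when $k\ne j-1$. So the set of angles spanned by $Q$ is
$$
B:=\{b_{j,k}\mid k\ne j,\,j-1\}.
$$
For each $j$, it contains the increasing sequence
\begin{equation}\label{row}
b_{j,j+1}<b_{j,j+2}<\cdots<b_{j,j+m-2}.
\end{equation}
Thus $|B|\ge m-2$. If equality holds, then $b_{j,j+1}=\min B$ for every $j$, and $Q$ is a regular polygon.
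This settles the case $P=Q$.

\paragraph{A circle and its center.}
Let $P=Q\cup\{0\}$, with $Q$ as above and $m=n-1$. We show that $a(P)\ge m$, unless $P$ is Example~(ii).
This is clear if $|B|\ge m$.

If $|B|=m-2$, then $Q$ is regular, and $B$ consists of multiples of $\pi/m$. For $m$ even we get
Example~(ii). For $m$ odd, the triangles $0q_1q_2$ and $0q_1q_3$ have base angles $\pi/2-\pi/m$ and
$\pi/2-2\pi/m$. Neither lies in $B$, so $a(P)\ge m$.

Suppose then that $|B|=m-1$. By \eqref{row}, each $b_{j,j+1}$ is one of the two smallest elements of $B$.
The set $X-X$ consists of $0$, the elements of $B$, and the elements $-b_{j,j+1}$, so
$|X-X|\le m+2<3m/2$. A standard argument now shows that $X-X$ is a subgroup of $\T$. Indeed, for $d=x-y$
with $x,y\in X$, both $X-x$ and $X-y$ lie in $X-X$, whence
$$
|X\cap(X+d)|=|(X-x)\cap(X-y)|\ge 2m-|X-X|>m/2 .
$$
So for any $d,d'\in X-X$ the sets $X+d$ and $X+d'$ meet, which means that $d-d'\in X-X$.

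Put $\beta:=\min_jb_{j,j+1}\le\pi/m$. One of the triangles $0q_jq_{j+1}$ has base angle $\pi/2-\beta$. If
this angle is not in $B$, then $a(P)\ge m$. If it is in $B$, then $\pi/2=(\pi/2-\beta)+\beta$ lies in the
group $X-X$, so $Q$ contains two antipodal points. Together with the center, they span the angle
$0\notin B$, and again $a(P)\ge m$.

\paragraph{A line and one or two further points.}
Let $q_1,\ldots,q_m$ be the points of $P$ on the $x$-axis, from left to right. We may assume that the
remaining points are $p=(0,1)$ and, possibly, $p'=(0,-1)$, so $m\ge n-2$. Let $0<x_1<\cdots<x_m<\pi$ be
the angles between the positive $x$-direction and the rays from $q_1,\ldots,q_m$ to $p$. For $j<k$, the
triangle $q_jpq_k$ has the angles
$$
x_j,\qquad x_k-x_j,\qquad \pi-x_k .
$$
Three collinear points span the angle $0$. So $P$ spans the distinct angles $0,x_1,\ldots,x_{m-1}$, and
$a(P)\ge m\ge n-2$.

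Suppose that $a(P)=n-2$. Then $p'\in P$, and $x_1,\ldots,x_{m-1}$ are all the angles of $P$ in $(0,\pi)$.
The $m-1$ distinct angles $x_k-x_1$, for $k\ge2$, must then be these same numbers, which gives
$x_k=kx_1$ for all $k$. The same applies to the $m-1$ angles $\pi-x_k$, for $k\ge2$, which gives
$\pi-x_m=x_1$. Hence $x_k=k\pi/(n-1)$. Finally, $\angle q_1pp'=\pi/2-x_1$ has to be a multiple of $x_1$, so
$n-1$ is even. Thus $P$ is Example~(iii), and the proof of Theorem~\ref{main} is complete. $\hfill\Box$

\end{document}
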